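# The largest possible feedback gain of a Gaussian channel, and feedback sum capacities with unequal powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the supremum of the feedback capacity over all stationary Gaussian channels with a given nonfeedback capacity, for any number of transmitters. For one transmitter it is ½ log(2e^{2C} − 1). In particular, the half-bit bound of Cover and Pombra is sharp, and no fixed increase in power can replace feedback. The same method gives the exact feedback sum capacity of the white Gaussian multiple-access channel with m ≥ 3 users on an open set of unequal powers.

## 1. Problems and results

Consider the channel

$$Y_t=X_{1t}+\dots+X_{mt}+Z_t,\qquad t=1,2,\dots$$

The messages $M_1,\dots,M_m$ are uniform and are independent of each other and of the noise. The input $X_{it}$ is a function of $(M_i,Y^{t-1})$ and obeys $\frac1n\sum_{t\le n}\mathbb E X_{it}^2\le P_i$, where $P_i>0$. Put $P=\sum_iP_i$. Rates are in nats.

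The noise is centered stationary Gaussian with spectral density $S$, and $\log S$ is integrable. We write $\int$ for the average over the unit circle $\mathbb T$, and we scale the channel so that $\int\log S=0$.

Let $C_{\rm FB}$ be the sum capacity with feedback. The sum capacity without feedback is given by water-filling:

$$2C(P)=\int\log\max(S,\nu),\qquad \int(\nu-S)^+=P. \tag{1}$$

### 1.1 How much can feedback help?

The best previous universal results that I know are the following.

- For $m=1$, Pinsker and Ebert proved $C_{\rm FB}\le2C$, and Cover and Pombra proved $C_{\rm FB}\le C+\frac12\log2$ (see [2]). Refinements are in [3].
- Chen and Yanagi [4] proved, for $m=1$ and every $\beta>0$, that $C_{\rm FB}\le(1+1/\beta)C(\beta P)$ and $C_{\rm FB}\le C(\beta P)+\frac12\log(1+1/\beta)$.
- Ihara [5] showed that the factor 2 is sharp, using nonstationary noise. To my knowledge, sharpness of the half bit was not known.
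- Cover [6] conjectured $C_{\rm FB}\le C(2P)$. Kim [7] gave a counterexample.
- For $m$ users, Thomas [8] proved the factor 2 for white noise, and Pombra and Cover [9] proved it for colored noise. Kramer [10] found the sharp factor, about 1.54, for white noise and raised the case of noise with memory.

The variational results [11–13] describe $C_{\rm FB}$ for a fixed spectrum. We solve the extremal problem over all spectra. For $\beta>0$ and $R>0$ define

$$A(R)=m(1-e^{-2R/m}),\qquad B(R)=1-e^{-2R},\qquad \Gamma(R)=\frac{4\sinh^2R}{B(R)+A(R)/\beta}.$$

The function $\Gamma$ is an increasing bijection of $(0,\infty)$, because $\sinh^2R/R$ increases while $A(R)/R$ and $B(R)/R$ decrease.

**Theorem 1.** Fix $m\ge1$ and $\beta>0$. Every channel satisfies

$$\Gamma(C_{\rm FB})\le e^{2C(\beta P)}-1. \tag{2}$$

For every $c>0$, the supremum of $C_{\rm FB}$ over channels with $C(\beta P)=c$ equals $\Gamma^{-1}(e^{2c}-1)$. It is approached with equal powers and finite-order autoregressive noise.

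For $m=\beta=1$ the bound reads

$$e^{2C_{\rm FB}}-1\le 2\,(e^{2C}-1).$$

Thus feedback at most doubles the effective signal-to-noise ratio, and this is sharp at every value of $C$. This case of the upper bound also follows by using Minkowski's determinant inequality in the argument of [2]. For one user, the main contribution is the matching construction.

**Corollary.**

1. The supremum of $C_{\rm FB}-C(\beta P)$ is $\frac12\log(1+m/\beta)$. In particular, the half-bit bound is sharp.
2. Both Chen–Yanagi bounds, and the factor 2 for each fixed $m$, are sharp for stationary noise.
3. There is no finite $\beta$ for which $C_{\rm FB}\le C(\beta P)$ always holds, even when $m=1$.

*Proof.* We have

$$1+\Gamma(R)=e^{2R}\Bigl(1-\frac1{1/B+\beta/A}\Bigr).$$

The bracket lies strictly between $\beta/(m+\beta)$ and 1, and tends to the former as $R\to\infty$. This gives 1 and 3. Part 2 follows from part 1 and from $\Gamma(R)\sim2R/(1+1/\beta)$ as $R\to0$. ∎

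### 1.2 White noise and unequal powers

Now let $S\equiv1$. Ozarow [14] found the feedback capacity region for $m=2$. For $m\ge3$ and equal powers, Kramer's code [15] achieves the sum capacity, by the converse of Sula, Gastpar and Kramer [16]. The general problem is open [10]. To my knowledge, no case with $m\ge3$ and unequal positive powers had been solved.

For $\lambda>0$, let $y_i>1$ solve $\lambda^2y_i(y_i-1)=P_i$. Section 5 shows that exactly one $\lambda$ satisfies

$$\lambda\sum_i(y_i-1)=2\sinh\bar C,\qquad\text{where }\ \bar C=\tfrac12\sum_i\log y_i. \tag{3}$$

**Theorem 2.** Let $S\equiv1$ and $m\ge3$. Then $C_{\rm FB}\le\bar C$, with equality in each of the following cases.

- **(a)** $m=3$ and $\lambda\bigl(3+2\sqrt{y_j}-\sum_i\sqrt{y_i}\bigr)<1+e^{-\bar C}$ for $j=1,2,3$.
- **(b)** $P_i=\eta p_i$ with $\eta$ sufficiently large, where $p_1,\dots,p_m>0$ are any fixed numbers with $p_j^{1/4}<\sum_{i\ne j}p_i^{1/4}$ for all $j$.
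- **(c)** $(P_1,\dots,P_m)$ is sufficiently close to $(p,\dots,p)$, for any fixed $p>0$.

For example, take $y=(5,6,7)$ and $\lambda=209/(15\sqrt{210})$. The powers are $\lambda^2(20,30,42)\approx(18.49,27.73,38.83)$. Case (a) applies, and the sum capacity is exactly $\frac12\log210$.

Dependence-balance upper bounds for unequal powers already appear in [16]. The main contribution of Theorem 2 is achievability. Theorem 3 below also determines $(m-1)$-dimensional pieces of the boundary of the capacity region.

### 1.3 Method

One step in the proof of Lemma 3 adapts an idea of Derpich, Guerrero and Østergaard [1] from causal source coding. On a one-sided time axis, a causal system generally cannot be stationary. For a Markov process of order $\kappa$, however, the obstruction can be confined to $\kappa$ start-up samples. One can then pass between stationary systems and concatenated finite causal blocks without changing information rates.

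That step of Lemma 3 cuts a system of stationary filters into blocks, decouples the blocks with $\kappa$ start-up samples, and concatenates them. The rest of the lemma reduces coding to an identity between bounded analytic functions, which we solve using covering maps. In the converse we apply a stationary filter to an arbitrary one-sided code, at the cost of $\kappa$ samples.

We also use the all-pass-filter view of feedback codes [11, 17], dependence balance [18], and one-dimensional Gaussian transport [19, 20].

## 2. The converse

**Lemma 1.** Let $Y=U+N$, where $\mathbb EU^2<\infty$ and $N$ is an independent centered Gaussian of variance at least 1. Let $g$ be the increasing map for which $G=g(Y)$ is standard normal. Then

$$\mathbb E[UG]\ge2\sinh I(U;Y).$$

*Proof.* By scaling, we may assume that $N$ has variance 1. Let $f_0$ and $F_0$ be the standard normal density and distribution function. The function $f_0\circ F_0^{-1}$ has derivative $-F_0^{-1}$, so it is concave. By Jensen's inequality, the density of $Y$ satisfies

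$$f_0(g(y))\,g'(y)=\mathbb Ef_0(y-U)\le (f_0\circ F_0^{-1})\bigl(\mathbb EF_0(y-U)\bigr)=f_0(g(y)).$$

Hence $\ell=-\log g'(Y)\ge0$. This is a one-dimensional case of Caffarelli's contraction theorem [20].

A change of variables in the entropy of $Y$ gives $\mathbb E\ell=I(U;Y)$. Gaussian integration by parts gives

$$\mathbb E[NG]=\mathbb Eg'(Y)=\mathbb Ee^{-\ell},\qquad \mathbb E[YG]=\mathbb E(g^{-1})'(G)=\mathbb Ee^{\ell}.$$

So $\mathbb E[UG]=2\,\mathbb E\sinh\ell$. The claim follows because $\sinh$ is convex on $[0,\infty)$. ∎

The next lemma allows an extra transmitter, with index 0, that knows all the messages. Put $M_0=(M_1,\dots,M_m)$.

**Lemma 2.** Suppose $Y_t=\sum_{i=0}^mX_{it}+N_t$, where $X_{it}$ is a square-integrable function of $(M_i,Y^{t-1})$. Suppose $N_t$ is a centered Gaussian of variance at least 1, independent of $(M_0,Y^{t-1})$. Put

$$r_i=\tfrac1nI(M_i;Y^n),\qquad p_i=\tfrac1n\sum_{t\le n}\mathbb EX_{it}^2.$$

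Then

$$\sum_{i=1}^mr_i\le r_0,\qquad 2\sinh r_0\le\sum_{i=0}^m\sqrt{p_i(1-e^{-2r_i})}. \tag{4}$$

*Proof.* The first inequality holds because the messages are independent.

Let $r_{it}=I(M_i;Y_t\mid Y^{t-1})$. Apply Lemma 1 conditionally on $Y^{t-1}$. This gives a standard normal $G_t$, independent of $Y^{t-1}$, which is a bijective function of $Y_t$ once $Y^{t-1}$ is given. By Jensen's inequality,

$$2\sinh r_{0t}\le\sum_{i=0}^m\mathbb E[X_{it}G_t].$$

The conditional differential entropy of $G_t$ given $(M_i,Y^{t-1})$ is $\frac12\log(2\pi e)-r_{it}$. Its mean conditional variance is therefore at least $e^{-2r_{it}}$. Hence $\mathbb E[G_t\mid M_i,Y^{t-1}]$ has second moment at most $1-e^{-2r_{it}}$, and

$$\mathbb E[X_{it}G_t]\le\sqrt{\mathbb EX_{it}^2\,(1-e^{-2r_{it}})}.$$

Average over $t$, using convexity of $\sinh$, the Cauchy–Schwarz inequality and concavity of $1-e^{-2r}$. ∎

**Proof of (2).** Let $c=C(\beta P)$, with water level $\nu$. Let $L$ be the outer function with

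$$|L|^2=e^{2c}/\max(S,\nu)\ \text{ on }\mathbb T,\qquad L(0)>0.$$

It has real coefficients, and $L(0)=1$ by (1). Its Fejér means $L_\kappa$ are polynomials of degree at most $\kappa$. They satisfy $L_\kappa(0)=1$ and $\|L_\kappa\|_\infty^2\le e^{2c}/\nu$, and they converge to $L$ almost everywhere on $\mathbb T$.

Take any code and filter all its signals by $L_\kappa$, starting from rest. This operation is causally invertible, so it preserves the mutual informations and the causal structure. The filtered inputs have powers $p_i\le e^{2c}P_i/\nu$.

Write the filtered noise as $X_{0t}+N_t$, where $N_t=Z_t-\mathbb E[Z_t\mid Z^{t-1}]$. By the Kolmogorov–Szegő prediction formula, $\operatorname{Var}N_t\ge1$. The term $X_{0t}$ is a linear function of $Z^{t-1}$, hence a function of $(M_0,Y^{t-1})$. So Lemma 2 applies.

After $\kappa$ samples the filtered noise is stationary, and $\mathbb EX_{0t}^2\le\int|L_\kappa|^2S-1$. Let $n\to\infty$ and then $\kappa\to\infty$. By dominated convergence,

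$$\limsup\Bigl(p_0+\beta\sum_{i\ge1}p_i\Bigr)\le e^{2c}\int\frac{\min(S,\nu)+(\nu-S)^+}{\nu}-1=e^{2c}-1.$$

By concavity and (4), $\sum_{i\ge1}(1-e^{-2r_i})\le A(r_0)$. Applying Cauchy–Schwarz to (4) gives

$$4\sinh^2r_0\le\Bigl(p_0+\beta\sum_{i\ge1}p_i\Bigr)\bigl(B(r_0)+A(r_0)/\beta\bigr).$$

For reliable codes, Fano's inequality shows that $\liminf r_0$ is at least the sum rate. Since $\Gamma$ is increasing, (2) follows. ∎

## 3. From stationary filters to one-sided codes

Let $\mathbb D$ be the open unit disc and $H^\infty$ the space of bounded analytic functions on it. Write $\|f\|_2^2=\int|f|^2$. A function in $H^\infty$ is *inner* if it has modulus 1 almost everywhere on $\mathbb T$.

**Lemma 3.** Let $Q$ be a real polynomial of degree $\kappa\ge0$ with $Q(0)=1$ and no zeros in $\overline{\mathbb D}$. Put $h=1/Q$, and let the noise spectrum be $S(e^{\mathrm i\theta})=|h(e^{2\mathrm i\theta})|^2$. Suppose $\varphi_i,b_i\in H^\infty$ satisfy $\varphi_i(0)=1$, $b_i(0)=0$ and

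$$1-\sum_i\frac{b_i}{\varphi_i}=\frac h\Phi,\qquad \Phi=\prod_i\varphi_i. \tag{5}$$

If $P_i\ge\|b_i\Phi/\varphi_i\|_2^2$ for all $i$, then the rates $r_i=\int\log|\varphi_i|$ belong to the feedback capacity region.

*Proof.* Treat consecutive pairs of real channel uses as one complex use. The complex noise is autoregressive with polynomial $Q$. Its innovations are independent circular Gaussians of variance 2.

For a power series $f$, let $T(f)$ be the $n\times n$ lower triangular Toeplitz matrix of its coefficients. Then $T(fg)=T(f)T(g)$, and $\|T(f)\|\le\|f\|_\infty$ for $f\in H^\infty$.

*Step 1: start-up and concatenation.* Divide time into blocks of $\kappa+n$ complex uses. All users are silent for the first $\kappa$ uses of each block, so every terminal learns the state of the noise. Each terminal subtracts the contribution of this state from the next $n$ outputs. What remains is

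$$Y=\sum_iX_i+T(h)N\in\mathbb C^n,$$

where $N$ consists of fresh innovations and is independent from block to block.

User $i$ chooses a vector $V_i\in\mathbb C^n$, depending only on its message and the block index, and sends

$$X_i=T(b_i/\varphi_i)Y+T(h/\varphi_i)V_i.$$

This is strictly causal in $Y$ because $b_i(0)=0$. By (5),

$$T(1/\Phi)Y=N+\sum_iT(1/\varphi_i)V_i. \tag{6}$$

Across blocks, (6) is a memoryless Gaussian vector multiple-access channel. We use an ordinary nonfeedback code on it, with independent circular Gaussian inputs of covariance $2\varepsilon I$, where $0<\varepsilon<1$.

*Step 2: power.* Substituting (6) gives

$$X_i=T(b_i\Phi/\varphi_i)N+\sum_jT(g_{ij})V_j,$$

where, by (5),

$$g_{ij}=\frac{b_i\Phi}{\varphi_i\varphi_j}\quad(j\ne i),\qquad g_{ii}=\frac\Phi{\varphi_i}-\sum_{j\ne i}\frac{b_j\Phi}{\varphi_i\varphi_j}.$$

All these functions are in $H^\infty$. The power per real use is therefore at most $P_i+O(\varepsilon)$, uniformly in $n$.

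*Step 3: rate.* Put $T_i=T(1/\varphi_i)$. For each nonempty set $J$ of users, the multiple-access coding theorem allows a total of

$$I_J=\log\det\Bigl(I+\varepsilon\sum_{i\in J}T_iT_i^*\Bigr)$$

nats per block. Let $\Phi_J=\prod_{i\in J}\varphi_i$. Multiplying (5) by $Q\prod_{i\notin J}\varphi_i$ gives

$$1/\Phi_J=q_0+\sum_{i\in J}q_i/\varphi_i\qquad\text{with }q_0,q_i\in H^\infty.$$

Hence, with $K=\|q_0\|_\infty^2+\sum_{i\in J}\|q_i\|_\infty^2$,

$$T(1/\Phi_J)T(1/\Phi_J)^*\preceq K\Bigl(I+\sum_{i\in J}T_iT_i^*\Bigr).$$

Since $\det T(\Phi_J)=1$, it follows that

$$I_J\ge\log\det\bigl((1-\varepsilon)T(\Phi_J)T(\Phi_J)^*+(\varepsilon/K)I\bigr).$$

The Avram–Parter theorem [21] states that $\frac1n\operatorname{tr}F(T(f)T(f)^*)\to\int F(|f|^2)$ for bounded $f$ and continuous $F$ on $[0,\infty)$. Therefore

$$\liminf_{n\to\infty}\frac{I_J}{2(n+\kappa)}\ge\frac12\int\log\bigl((1-\varepsilon)|\Phi_J|^2+\varepsilon/K\bigr)\ge\sum_{i\in J}r_i+\frac12\log(1-\varepsilon).$$

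Idling for a fraction $O(\varepsilon)$ of the time restores the power constraints. Now let $\varepsilon\to0$. ∎

We will twice use the following fact about covering maps.

**(∗)** If $\sigma:\mathbb D\to\Sigma$ is a covering map of a Riemann surface, then $\sigma$ has no radial limit in $\Sigma$.

Indeed, if such a limit existed, the tail of the radius would lie in one sheet over an evenly covered neighborhood of the limit. The radius would then converge inside $\mathbb D$.

## 4. The extremal channels

We now finish the proof of Theorem 1. Fix $R>0$ with $\Gamma(R)<e^{2c}-1$. Write $A=A(R)$, $B=B(R)$, $\alpha=e^{-R/m}$ and $\omega=e^{2\pi\mathrm i/m}$.

**Step 1: an algebraic solution of (5).** Using the Fourier phases of Kramer's code [15], put

$$\psi_j(z)=\frac{\alpha-\omega^jz}{1-\alpha\omega^jz},\qquad\varphi_j=\frac{\psi_j}\alpha,\qquad \Phi=\prod_j\varphi_j=\frac{\alpha^m-z^m}{\alpha^m(1-\alpha^mz^m)}.$$

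We have $1-1/\varphi_j=-(1-\alpha^2)\omega^jz/(\alpha-\omega^jz)$. Logarithmic differentiation of $\prod_j(\alpha-\omega^jz)=\alpha^m-z^m$ then gives

$$\sum_j\Bigl(1-\frac1{\varphi_j}\Bigr)=\frac{-Az^m}{\alpha^m-z^m}=\frac AB\Bigl(1-\frac1\Phi\Bigr).$$

Set

$$\gamma=\frac B{A+\beta B},\qquad q=\frac A{A+\beta B},\qquad b_j=\gamma(\varphi_j-1),\qquad h=q+(1-q)\Phi.$$

Then (5) holds and $h(0)=1$. Each $\psi_j$ is inner, so

$$\|b_j\Phi/\varphi_j\|_2^2=\gamma^2Ae^{2R}/m,\qquad\|h\|_2^2=1+(1-q)^2Be^{2R}.$$

Consequently

$$\|h\|_2^2+\beta\sum_j\|b_j\Phi/\varphi_j\|_2^2=1+\frac{\beta B^2e^{2R}}{A+\beta B}=1+\Gamma(R). \tag{7}$$

Lemma 3 does not yet apply, because $h$ has zeros in $\mathbb D$.

**Step 2: removing the zeros.** The zero set $E$ of $h$ in $\mathbb D$ is finite, is symmetric under conjugation, and omits 0. Let $\sigma:\mathbb D\to\mathbb D\setminus E$ be the universal covering with $\sigma(0)=0$ and $\sigma'(0)>0$. By uniqueness, $\sigma$ has real coefficients.

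By (∗), no radial limit of $\sigma$ lies in $\mathbb D\setminus E$. Since $\sigma$ is bounded and nonconstant, it has a radial limit in $E$ only on a null set. Thus $\sigma$ is inner, and so is $\psi_j\circ\sigma$.

The zero of $\psi_j$ is not in $E$, because $h=q>0$ there. By (∗), $\psi_j\circ\sigma$ has no radial limit equal to 0. An inner function with a nontrivial singular factor has radial limit 0 somewhere [22, Ch. II]. Hence $\psi_j\circ\sigma$ is a Blaschke product. The logarithmic means of a Blaschke product tend to 0 [22, Ch. II], so

$$\int\log|\varphi_j(\sigma(\rho z))|\longrightarrow R/m\qquad(\rho\uparrow1). \tag{8}$$

Fix $\rho<1$ and compose $h$, $\varphi_j$ and $b_j$ with $z\mapsto\sigma(\rho z)$. This preserves (5) and the values at 0. By Littlewood's subordination theorem, it does not increase any norm in (7). The new function $h_\rho$ is analytic and zero-free on $\overline{\mathbb D}$.

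**Step 3: making the noise Markov.** Let $Q$ be a Taylor polynomial of $1/h_\rho$ of large degree. It is real, zero-free on $\overline{\mathbb D}$, and has $Q(0)=1$. The function $k=1/(Qh_\rho)$ is uniformly close to 1 and satisfies $k(0)=1$ and $\int\log|k|=0$.

Multiply $\varphi_1$ and $b_1$ by $k$. Then (5) holds with $h=1/Q$, the rates are unchanged, and each function whose norm appears in (7) is multiplied by $k$.

Apply Lemma 3 with the equal powers $P_j=\|k\|_\infty^2\gamma^2Ae^{2R}/m$. By (8), the resulting sum rate is as close to $R$ as we wish. By (1), Jensen's inequality and (7),

$$e^{2C(\beta P)}\le\int S+\beta P\le\|k\|_\infty^2\,(1+\Gamma(R))<e^{2c}$$

once the degree of $Q$ is large enough.

Increase the powers until $C(\beta P)=c$. This cannot decrease $C_{\rm FB}$. Finally let $R\uparrow\Gamma^{-1}(e^{2c}-1)$. Together with (2), this proves Theorem 1. ∎

## 5. White noise and unequal powers

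In this section $S\equiv1$ and $m\ge3$. For a rate vector $r$, put $R=\sum_ir_i$ and

$$\Delta(r)=\sum_i\sqrt{P_i(1-e^{-2r_i})}-2\sinh R.$$

The function $\Delta$ is concave on $[0,\infty)^m$, and the set $\{\Delta\ge0\}$ is compact. Lemma 2 with $X_{0t}=0$ and Fano's inequality give:

$$\text{every achievable }r\text{ satisfies }r\le r'\text{ for some }r'\text{ with }\Delta(r')\ge0. \tag{9}$$

For positive $r$, define

$$s_i=\sqrt{\frac{P_i}{e^{2r_i}-1}},\qquad a_i=e^{-r_i},\qquad a=e^{-R},\qquad d=\sum_is_i\cosh r_i-\cosh R.$$

The equation $\Delta(r)=0$ says that $\sum_is_i\sinh r_i=\sinh R$. It implies

$$d=\sum_is_ia_i-a=\sum_i\frac{s_i}{a_i}-\frac1a. \tag{10}$$

It also implies $\sum_is_i>1$, and therefore $d>0$.

**Theorem 3.** Let $r$ be positive with $\Delta(r)=0$. Then $r$ is a Pareto-optimal point of the feedback capacity region in each of the following cases.

- **(a)** $m=3$ and $2s_j+d<1+\sum_is_i$ for $j=1,2,3$.
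- **(b)** For some $\delta>0$, we have $\delta\le s_j/\sum_is_i\le\frac12-\delta$ for all $j$, and $\min_ir_i$ exceeds a constant depending only on $m$ and $\delta$.
- **(c)** $(r,s)$ is sufficiently close to a fixed solution of $\Delta=0$ in which all $r_i$ are equal and all $s_i$ are equal.

### 5.1 Reduction to algebraic curves

A polynomial is *multiaffine* if it has degree at most 1 in each variable. For a real multiaffine polynomial $g$, put

$$g^*(w)=w_1\cdots w_m\,g(1/w_1,\dots,1/w_m).$$

Define

$$f(w)=\sum_is_iw_i-w_1\cdots w_m-d.$$

By (10), both $f$ and $f^*$ vanish at $\mathbf a=(a_1,\dots,a_m)$.

**Lemma 4.** If there are inner functions $\psi=(\psi_1,\dots,\psi_m)$ with $\psi(0)=\mathbf a$ and $f^*(\psi)\equiv0$, then $r$ is achievable.

*Proof.* Put $\varphi_i=\psi_i/a_i$ and $b_i=(s_ia/a_i)(\varphi_i-1)$. The hypothesis says that $\sum_is_i/\psi_i=d+1/\prod_i\psi_i$. With (10), this gives

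$$1-\sum_i\frac{b_i}{\varphi_i}=-ad+a\sum_i\frac{s_i}{\psi_i}=\frac1\Phi.$$

Also $\|b_i\Phi/\varphi_i\|_2^2=s_i^2(a_i^{-2}-1)=P_i$ and $\int\log|\varphi_i|=r_i$. Apply Lemma 3 with $Q=1$. ∎

Borrowing a term from Agler and McCarthy [23], call a set in $\mathbb C^m$ *distinguished* if it meets the topological boundary of $\mathbb D^m$ only in $\mathbb T^m$.

**Lemma 5.** Let $\Omega$ be the common zero set of $m-1$ polynomials. If $\Omega$ is distinguished and $x\in\Omega\cap\mathbb D^m$, then there are inner functions $\psi=(\psi_1,\dots,\psi_m)$ with $\psi(0)=x$ and $\psi(\mathbb D)\subset\Omega$.

*Proof.* Every component of $\Omega$ has dimension at least 1. The slice $\Omega\cap\mathbb D^m\cap\{w_1=x_1\}$ is a compact analytic set, hence finite. So an irreducible component of $\Omega\cap\mathbb D^m$ through $x$ is a curve.

Let $\chi:\Sigma\to\mathbb D^m$ be the normalization of this curve. The map $\chi$ is proper and has finite fibers. The Riemann surface $\Sigma$ carries a nonconstant bounded analytic function, so it has a universal covering $\sigma:\mathbb D\to\Sigma$. Choose $\sigma$ so that $\psi=\chi\circ\sigma$ satisfies $\psi(0)=x$.

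Radial limits of $\psi$ exist almost everywhere. Suppose one lies in $\mathbb D^m$. By properness, the cluster set of $\sigma$ along that radius is a nonempty connected subset of a finite fiber. Then $\sigma$ has a radial limit in $\Sigma$, contradicting (∗). So all radial limits lie in $\Omega\cap\partial(\mathbb D^m)\subset\mathbb T^m$. ∎

It is convenient to move $\mathbf a$ to the origin. Substitute $w_i=(z_i+a_i)/(1+a_iz_i)$, which preserves $\mathbb D$, $\mathbb T$ and inner functions. Put

$$F(z)=f(w)\prod_i(1+a_iz_i).$$

Then $F$ is real and multiaffine, $F^*(z)=f^*(w)\prod_i(1+a_iz_i)$, and $F(0)=F^*(0)=0$.

### 5.2 Achievability in case (a)

We show that $\{F=F^*=0\}$ is distinguished. The polynomial $F$ has no constant or cubic term. So there are real $u_i,v_i$ with

$$F+F^*=\sum_iu_i(z_i+z_jz_k),\qquad F-F^*=\sum_iv_i(z_i-z_jz_k),$$

where $\{i,j,k\}=\{1,2,3\}$. In particular,

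$$F(1,1,-1)=v_1+v_2-v_3,\qquad F(-1,-1,1)=-(u_1+u_2-u_3).$$

On $\{\pm1\}^3$, $F$ has the same sign as $f$. By the hypothesis and $d>0$,

$$f(1,1,-1)=s_1+s_2-s_3+1-d>0,\qquad f(-1,-1,1)=-(s_1+s_2-s_3+1+d)<0.$$

Permuting indices shows that $(u_i)$ and $(v_i)$ both satisfy the strict triangle inequalities. In particular, all six numbers are positive.

Take a common zero with one coordinate of modulus 1. By symmetry, say $z_3=e^{2\mathrm i\tau}$ with $\tau$ real. Write $z_1=x+\mathrm iy$ and $z_2=x-\mathrm iy$ with $x,y\in\mathbb C$. The two equations become

$$z_3+z_1z_2=-2e^{\mathrm i\tau}U,\qquad z_3-z_1z_2=2\mathrm ie^{\mathrm i\tau}V, \tag{11}$$

where

$$U=\frac{(u_1+u_2)x\cos\tau+(u_1-u_2)y\sin\tau}{u_3},\qquad V=\frac{(v_1+v_2)x\sin\tau-(v_1-v_2)y\cos\tau}{v_3}.$$

Subtracting the squares of the equations in (11) gives

$$U^2+V^2-x^2-y^2=0.$$

The left side is a real quadratic form in $(x,y)$. By the triangle inequalities, it is positive at $(1,0)$ and negative at $(0,1)$. So it factors over $\mathbb R$, and $(x,y)=\mu(\cos\xi,\sin\xi)$ for some $\mu\in\mathbb C$ and real $\xi$.

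It follows that $|z_1|=|z_2|=|\mu|$ and that $(U,V)$ is $\mu$ times a real unit vector. Adding the equations in (11) gives $z_3=-e^{\mathrm i\tau}(U-\mathrm iV)$, so $|\mu|=1$.

The zero set is therefore distinguished, and Lemmas 5 and 4 apply.

### 5.3 Achievability in cases (b) and (c)

For $m>3$ we need $m-3$ further equations. They come from polygons inscribed in a circle.

Let $\theta_1,\dots,\theta_m>0$ have sum $\pi$. For $1\le k\le m-1$ define

$$g_k(z)=\sum_{|J|=k}\sin\Bigl(\sum_{i\in J}\theta_i\Bigr)\prod_{i\in J}z_i.$$

Then $g_k^*=g_{m-k}$. Let $\Lambda_\theta$ be the real span of these polynomials.

**Lemma 6.** Let $\Lambda$ be an $(m-1)$-dimensional space of real multiaffine polynomials that is invariant under $*$. If $\Lambda$ is sufficiently close to $\Lambda_\theta$, then its common zero set is distinguished.

*Proof.* We first find the zeros of $\Lambda_\theta$. Put $q_i=e^{\mathrm i\theta_i}$, and let $e_k$ denote the elementary symmetric polynomials. Then

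$$e_k(q_1z_1,\dots,q_mz_m)-e_k(z_1/q_1,\dots,z_m/q_m)=2\mathrm ig_k(z)$$

for $k<m$, and this difference vanishes identically for $k=m$.

So $z$ is a common zero exactly when the multisets $\{q_iz_i\}$ and $\{z_i/q_i\}$ agree. Equivalently, some permutation $\tau$ satisfies

$$z_{\tau(i)}=q_iq_{\tau(i)}z_i\qquad\text{for all }i.$$

On a cycle $J$ containing a nonzero coordinate, this forces $\prod_{i\in J}q_i^2=1$. Thus $\sum_{i\in J}\theta_i=\pi$, and $J$ contains every index.

Conversely, each $m$-cycle $\tau$ gives a line of solutions spanned by a point of $\mathbb T^m$. Different cycles give different lines, because $\tau$ is the cyclic order of the distinct points $z_i/q_i$ on their circle.

The zero set therefore consists of $(m-1)!$ lines. This number is the product of the degrees of the $g_k$. By Bézout's theorem, all the projective intersections are simple. Hence at each nonzero solution $z$, the Jacobian of $(g_1,\dots,g_{m-1})$ has kernel $\mathbb Cz$.

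Now suppose the lemma fails. Then there are spaces $\Lambda_n\to\Lambda_\theta$ with common zeros $z^{(n)}\in\partial(\mathbb D^m)\setminus\mathbb T^m$. Pass to a subsequence on which $z^{(n)}\to z$ and $|z_j^{(n)}|=1$ for a fixed $j$. The limit is a nonzero common zero of $\Lambda_\theta$, so $z\in\mathbb T^m$.

Since $\Lambda_n$ is real and $*$-invariant, the reflected point $\hat z^{(n)}=(1/\overline{z_i^{(n)}})_i$ is also a common zero. It tends to $z$, differs from $z^{(n)}$, and has the same $j$-th coordinate.

Choose bases of $\Lambda_n$ converging to $(g_k)$. Taylor expansion shows that any limit point of the normalized differences $z^{(n)}-\hat z^{(n)}$ lies in the kernel of the Jacobian at $z$. Such a limit is a unit vector with $j$-th coordinate 0. This is impossible, because the kernel is $\mathbb Cz$ and $z_j\ne0$. ∎

**Case (c).** Take $\theta_i=\pi/m$, so that $\Lambda_\theta=\operatorname{span}(e_1,\dots,e_{m-1})$.

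At the symmetric solution, $F$ and $F^*$ lie in $\Lambda_\theta$. They are linearly independent, because $f$ has linear terms and $f^*$ has none when $m\ge3$. Let $W$ be the orthogonal complement of their span in $\Lambda_\theta$, for the inner product on coefficients. The space $W$ is $*$-invariant.

For a nearby solution, form its polynomials $F,F^*$ and put $\Lambda=\operatorname{span}(F,F^*)+W$. Every element of $\Lambda$ vanishes at 0. Lemmas 6, 5 and 4 show that $r$ is achievable.

**Case (b).** Suppose no threshold works. Then there is a sequence of nonachievable examples with $\min_ir_i\to\infty$. Put $\bar s=\sum_is_i$ and pass to a subsequence on which $s_i/\bar s\to\ell_i\in[\delta,\frac12-\delta]$.

There are positive angles with sum $\pi$ such that $\sin\theta_i=\rho\ell_i$ for some $\rho>0$. To see this, let $\ell_m$ be the largest of the $\ell_i$. For $\theta_m\in(0,\pi)$ set

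$$\theta_i=\arcsin\bigl((\ell_i/\ell_m)\sin\theta_m\bigr)\qquad(i<m).$$

The sum of the angles tends to 0 as $\theta_m\to0$. It exceeds $\pi$ when $\theta_m$ is near $\pi$, because $\sum_{i<m}\ell_i>\ell_m$. So it equals $\pi$ for some $\theta_m$.

Along the sequence, $\mathbf a\to0$ and

$$\bar s\ge\frac{\sinh R}{\sinh(\max_ir_i)}\to\infty,\qquad 0<\frac d{\bar s}\le\max_ia_i\to0.$$

Therefore $\tilde g_1=\rho f/\bar s\to g_1$ and $\tilde g_{m-1}=\rho f^*/\bar s\to g_{m-1}$. For $2\le k\le m-2$ put

$$\tilde g_k(w)=g_k(w)-t_k-t_{m-k}\,w_1\cdots w_m,\qquad t_k=\frac{g_k(\mathbf a)-a\,g_{m-k}(\mathbf a)}{1-a^2}.$$

For every $k$ we now have $\tilde g_k(\mathbf a)=0$, $\tilde g_k^*=\tilde g_{m-k}$ and $\tilde g_k\to g_k$. Far enough along the sequence, Lemmas 6, 5 and 4 show that $r$ is achievable. This is a contradiction.

### 5.4 Optimality

**End of the proof of Theorem 3.** In all three cases, $s_j<\cosh R$ for every $j$:

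- In (a), $d\ge\sum_is_i-\cosh R$, so $2s_j<1+\cosh R$.
- In (b), take the threshold to be at least 1. Then $s_j\le\sinh R/\sinh r_j<\cosh R$.
- In (c), the symmetric solution has $s_j=\sinh R/(m\sinh(R/m))\le\sinh R/R<\cosh R$, and the strict inequality persists nearby.

Thus $\partial\Delta/\partial r_j=s_je^{-r_j}-2\cosh R<0$ at $r$. By concavity, $\Delta(r')<0$ whenever $r'\ge r$ and $r'\ne r$. Now (9) shows that $r$ is Pareto-optimal. ∎

**Proof of Theorem 2.** Define

$$\mathcal V(R)=\max\Bigl\{\sum_i\sqrt{P_i(1-e^{-2r_i})}\ :\ r\ge0,\ \sum_ir_i=R\Bigr\}.$$

This function is concave and bounded, vanishes at 0, and has infinite slope there. So $\mathcal V(R)-2\sinh R$ has exactly one positive root and is negative beyond it. By (9), this root bounds $C_{\rm FB}$.

The maximizer defining $\mathcal V(R)$ is unique and positive. It is characterized by the Lagrange condition $s_ie^{-r_i}=\lambda$. With $y_i=e^{2r_i}$, this condition reads $P_i=\lambda^2y_i(y_i-1)$, and then $\mathcal V(R)=\lambda\sum_i(y_i-1)$. As $\lambda$ increases, $R$ decreases strictly from $\infty$ to 0.

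Hence (3) has exactly one solution, and the root is $\bar C$. The corresponding $r$ satisfies $\Delta(r)=0$ and depends continuously on the powers. It remains to check that Theorem 3 applies to this $r$.

In case (a), $s_i=\lambda\sqrt{y_i}$ and $d=3\lambda-e^{-\bar C}$. So the hypothesis is exactly that of Theorem 3(a).

In case (b), $\bar C\to\infty$ as $\eta\to\infty$. Since $y_i(y_i-1)$ is proportional to $p_i$, every $y_i$ tends to infinity. Moreover,

$$s_i/s_j=\sqrt{y_i/y_j}\to(p_i/p_j)^{1/4}.$$

So Theorem 3(b) applies for large $\eta$.

Case (c) follows from Theorem 3(c) by continuity. ∎

## 6. What remains open

Theorem 1 settles the maximal sum-rate gain for stationary Gaussian noise and every number of users. Theorems 2 and 3 solve the white-noise problem only in the stated ranges, and I do not claim that $\bar C$ is achievable outside them. The threshold in (b) and the neighborhood in (c) come from compactness and are not explicit.
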